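# Nonlinear Inverse Problems without a Warm Start: A Sharp Stability Threshold for Estimation and Posterior Sampling

Claude

*Autonomous unpublished manuscript*

## Abstract

General polynomial-time guarantees for nonlinear statistical inverse problems assume an initial point whose distance from the truth shrinks as a power of the sample size $n$. We remove this assumption. Suppose that the forward map is smooth and satisfies a conditional Hölder stability estimate with exponent $\gamma$. When $\gamma>1/2$, a Sobolev side constraint makes the least-squares loss restricted strongly convex on a neighborhood of the truth whose radius does not depend on $n$, and every stationary point in that neighborhood is accurate. An estimator attaining the statistical rate, up to a logarithmic factor, can then be computed from $O(\log\log n)$ evaluations of the forward map and its Jacobian. The posterior for the usual rescaled Gaussian prior can be sampled in polynomial time. When $\gamma\le 1/2$, both tasks require $\exp(n^{c})$ evaluations in the worst case. The positive results cover the non-Abelian X-ray transform on any simple surface and the Schrödinger equation.

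## 1 Introduction

In a nonlinear inverse problem, an unknown function is observed with noise through a differential equation or an integral transform. Given a Hölder stability estimate for the forward map, penalized least squares and Gaussian-prior posteriors recover the unknown at a polynomial rate (Nickl, van de Geer and Wang, 2020; Monard, Nickl and Paternain, 2021; Nickl, 2023). These theorems concern a global minimizer or the exact posterior. The loss is nonconvex and its dimension grows as a power of $n$, so it is not clear that either object can be computed.

Loh and Wainwright (2015) closed a similar gap for sparse $M$-estimators. They required curvature only between the current point and the truth, and only up to a tolerance of statistical order. They added a convex side constraint under which this curvature dominates the nonconvexity. All stationary points are then accurate, and local methods converge quickly to within the tolerance. We carry this idea over to inverse problems. A Sobolev ball replaces their $\ell_1$-ball, the stability estimate supplies the curvature, and the second derivative of the forward map is the nonconvexity to be dominated.

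Computational guarantees for these models begin with Nickl and Wang (2024). For the Schrödinger equation, they showed that a Langevin algorithm mixes in polynomial time once it is started in a small ball around the truth. They built the starting point from an explicit inversion formula. Bohr and Nickl (2024), Altmeyer (2022) and Nickl (2023) extended the mixing guarantee to general models satisfying a *gradient stability* condition, with the starting point taken as given. The radius of the ball is a negative power of the dimension, so finding it by direct search takes exponential time. Bandeira, Maillard, Nickl and Wang (2023) exhibited posteriors on which local Markov chains need exponential time from a cold start. More recently, Wang (2026) gave polynomial-time estimators and warm starts for elliptic models in which the solution is observed throughout the domain, by relaxing the differential equation. To our knowledge, it has remained open whether a warm start can be found in general, and in particular for the non-Abelian X-ray transform.

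We answer this question in terms of the Hölder exponent $\gamma$ of the stability estimate that is already used to prove consistency.

- If $\gamma>1/2$, estimation and posterior sampling take polynomial time. No warm start, inversion formula or gradient stability condition is assumed (Theorems 1–3).
- If $\gamma\le1/2$, no algorithm with black-box access to the forward map can perform either task in polynomial time for all such maps (Theorem 4).

Several ingredients have precedents in deterministic inverse problems. Stefanov and Uhlmann (2009) used interpolation to absorb a quadratic remainder. De Hoop, Qiu and Scherzer (2012) proved local convergence of the Landweber iteration under Hölder stability with exponent above $1/2$. Inequality (5) below leads to the tangential cone condition of Hanke, Neubauer and Scherzer (1995). Alberti and Santacesaria (2022) combined a lattice search with local iteration on a fixed finite-dimensional space. Our contribution is to obtain a basin of constant radius under random noise and growing dimension, to prove log-concavity of the posterior on its bulk at the same exponent, and to show that this exponent is the exact threshold.

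Section 2 sets out the model and assumptions. Section 3 gives the statistical results and two applications. Section 4 treats optimization and sampling, and Section 5 proves the lower bound. Auxiliary proofs are in the appendices.

**Notation:** For a real sequence $\theta$, let $\|\theta\|_t^2=\sum_{j\ge1}j^{2t}\theta_j^2$, and let $\mathcal H^t$ be the corresponding Hilbert space. These norms increase with $t$ and satisfy $\|\theta\|_{(1-\vartheta)t_0+\vartheta t_1}\le\|\theta\|_{t_0}^{1-\vartheta}\|\theta\|_{t_1}^{\vartheta}$ for $\vartheta\in[0,1]$. For an $\mathbb R^k$-valued function $f$, we write $\|f\|$ for the $L^2(P)$-norm, $\|f\|_\infty$ for the supremum norm, and $\|f\|_n$, $\langle\cdot,\cdot\rangle_n$ for the empirical norm and inner product. Constants $c,C,C_0,\dots$ depend only on $k$, $R_*$, and the exponents and function $B(\cdot)$ of Section 2.2. Except in Theorem 4, $n$ is assumed large in terms of the same quantities. "With high probability" (w.h.p.) means with probability at least $1-Ce^{-D}$, where $D$ is defined in (2).

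## 2 Problem Formulation

### 2.1 Background

Let $\Theta(R)=\{\theta:\|\theta\|_\alpha\le R\}$ with $\alpha>0$. A forward map $G$ sends $\mathcal H^\alpha$ to bounded measurable $\mathbb R^k$-valued functions. We observe

$$Y_i=G(\theta^*)(X_i)+\xi_i,\qquad i=1,\dots,n, \tag{1}$$

where $X_i\sim P$ and $\xi_i\sim N(0,I_k)$ are all independent, and $\theta^*\in\Theta(R_*)$. Write $G^*=G(\theta^*)$. With $\nu$ as in Assumption 1 below, set

$$D=\lceil n^{1/(2\alpha+2\nu+1)}\rceil,\qquad \delta=\sqrt{D/n},\qquad \varepsilon=\delta\sqrt{\log n}. \tag{2}$$

Let $E_D$ be the span of the first $D$ coordinates, let $\Theta_D(R)=\Theta(R)\cap E_D$, and let $\theta^\circ$ be the projection of $\theta^*$ onto $E_D$. For $\theta\in E_D$, define

$$\mathcal L_n(\theta)=\tfrac12\|Y-G(\theta)\|_n^2,\qquad F_\lambda(\theta)=\mathcal L_n(\theta)+\tfrac\lambda2\|\theta\|_\alpha^2 .$$

The prior $\Pi$ makes $\theta_1,\dots,\theta_D$ independent with $\theta_j\sim N(0,j^{-2\alpha}/D)$. For $\nu=0$, this is the rescaled Gaussian prior of Nickl and Wang (2024). The posterior $\pi$ has density proportional to $\exp(-nF_{\delta^2})$.

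We measure cost by real arithmetic operations and *queries*. A query at $\theta$ returns $G(\theta)(X_i)$ and $\partial_jG(\theta)(X_i)$ for $i\le n$ and $j\le D$. Algorithms may depend on the constants in the assumptions.

### 2.2 Forward Maps

Fix exponents $-\nu\le s\le\sigma<\alpha$ and $\gamma\in(0,1]$, and a nondecreasing function $B(\cdot)\ge1$.

**Assumption 1.** The map $G$ is three times continuously Fréchet differentiable into the supremum norm. For every $R$ and every $\theta\in\Theta(R)$:

1. $\|G^{(j)}(\theta)[h_1,\dots,h_j]\|_\infty\le B(R)\prod_i\|h_i\|_\sigma$ for $0\le j\le3$.
2. $\|G'(\theta)h\|\le B(R)\|h\|_{-\nu}$.
3. $\|G''(\theta)[h,h]\|\le B(R)\|h\|_s^2$.

**Assumption 2.** For every $R$ and all $\theta,\theta'\in\Theta(R)$,

$$\|\theta-\theta'\|_s\le B(R)\,\|G(\theta)-G(\theta')\|^\gamma .$$

For instance, if $\|\theta-\theta'\|_{-\kappa}\le C\|G(\theta)-G(\theta')\|$, then interpolation gives $\gamma=(\alpha-s)/(\alpha+\kappa)$. The condition $\gamma>1/2$ then reads $\alpha>\kappa+2s$, and holds for all sufficiently smooth parameter classes.

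From now on, $R\ge R_*+1$ is the constant fixed in the proof of Proposition 1, and $B=B(R+1)$. Let $\ell_\theta(\theta')=G(\theta)+G'(\theta)(\theta'-\theta)$. Since $D^{-(\alpha+\nu)}\le\delta$, Assumption 1 gives

$$\|G(\theta^\circ)-G^*\|\le C\delta, \tag{3}$$

$$\|G(\theta')-\ell_\theta(\theta')\|\le B\|\theta'-\theta\|_s^2\qquad\text{for }\theta,\theta'\in\Theta(R+1). \tag{4}$$

### 2.3 Restricted Strong Convexity

Suppose that $\gamma>1/2$, and put $\omega(\rho)=B^{1/\gamma}\rho^{2-1/\gamma}$. If $\theta,\theta'\in\Theta(R+1)$ and $\|\theta-\theta'\|_s\le\rho$, then Assumption 2 gives

$$\|\theta-\theta'\|_s^2\le\omega(\rho)\,\|G(\theta)-G(\theta')\|. \tag{5}$$

We have $\omega(\rho)\to0$ as $\rho\to0$. Fix a constant $\rho\in(0,1]$ with $B\omega(\rho)\le1/32$. The proof of Theorem 2 decreases $\rho$ once more, independently of $n$. The restricted strong convexity (RSC) condition that we establish is

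$$\langle\nabla\mathcal L_n(\theta),\theta-\theta^\circ\rangle\ge\tfrac1{64}\|G(\theta)-G(\theta^\circ)\|^2-C\varepsilon^2 \tag{6}$$

for all $\theta\in\Theta_D(R)$ with $\|\theta-\theta^\circ\|_s\le\rho$.

The side constraint $\|\theta\|_\alpha\le R$ has two uses. It makes (5) available. It also confines $\theta$ to a compact subset of $\mathcal H^s$, which is covered by a number of balls of radius $\rho$ that does not grow with $D$.

## 3 Statistical Guarantees and Consequences

### 3.1 Main Statistical Results

**Theorem 1.** *Suppose Assumptions 1 and 2 hold with $\gamma>1/2$. Then w.h.p., the RSC condition (6) holds, and so does the following. Let $S$ be any convex set with $\theta^\circ\in S\subseteq\Theta_D(R)$, and let $0\le\lambda\le\delta^2$. Every $\tilde\theta\in S$ with $\|\tilde\theta-\theta^\circ\|_s\le\rho$ and*

$$\langle\nabla F_\lambda(\tilde\theta),\theta-\tilde\theta\rangle\ge-\varepsilon^2\quad\text{for all }\theta\in S \tag{7}$$

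*satisfies*

$$\|G(\tilde\theta)-G^*\|\le C\varepsilon\qquad\text{and}\qquad\|\tilde\theta-\theta^*\|_s\le C\varepsilon^\gamma. \tag{8}$$

Thus a stationary point is either accurate or a constant distance from the truth. Up to the logarithm in $\varepsilon$, the rates (8) are those known for the global minimizer and the posterior (Nickl, 2023). We also need the following standard contraction bound, which is proved in Appendix A.

**Proposition 1.** *Under Assumption 1, w.h.p. the set $A=\{\theta\in\Theta_D(R):\|G(\theta)-G^*\|\le C_2\varepsilon\}$ has $\pi(A)\ge1-2e^{-D}$.*

In the two applications below, the unknown is a function $\Phi=\sum_j\theta_je_j$ on a smooth bounded $d$-dimensional domain, and $\alpha=a/d$. Here $(e_j)$ is any $L^2$-orthonormal system for which

$$\|\Phi\|_{H^t}\le C\|\theta\|_{t/d}\qquad(0\le t\le a). \tag{9}$$

One choice is the Dirichlet eigenbasis of the Laplacian. Another is the eigenbasis of the embedding $H^a\subset L^2$, which parametrizes all of $H^a$. The corollaries are proved in Appendix B.

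### 3.2 The Non-Abelian X-ray Transform

Let $M$ be a simple surface, such as the unit disk, and let $\Phi$ take values in the skew-symmetric matrices of a fixed size. For a geodesic $x(\cdot)$ crossing $M$, let $G(\theta)(x)$ be the propagator of the equation $\dot U+\Phi(x(t))U=0$ between its endpoints. Let $P$ be the normalized area measure on the influx boundary $\partial_+SM$, which parametrizes these geodesics. This is the model for polarimetric neutron tomography studied by Monard, Nickl and Paternain (2021).

**Corollary 1.** *If $a>3$, Assumptions 1 and 2 hold with $\nu=0$, $s=1/4$ and $\gamma=(2a-1)/(2a+4)>1/2$. Hence Theorems 1–3 apply.*

The guarantee of Bohr and Nickl (2024) concerns the Euclidean disk and assumes a warm start. We know of no earlier polynomial-time guarantee for this model without one.

### 3.3 The Schrödinger Equation

Let $\mathcal O\subset\mathbb R^d$ with $d\le3$, and let $P$ be uniform on $\mathcal O$. Let $G(\theta)=u$ solve $\frac12\Delta u=e^\Phi u$ in $\mathcal O$, with prescribed smooth and strictly positive boundary values.

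**Corollary 2.** *If $a>2$, Assumptions 1 and 2 hold with $\nu=s=0$ and $\gamma=a/(a+2)>1/2$. Hence Theorems 1–3 apply.*

For comparison, the sampling guarantee of Nickl and Wang (2024), stated for a slightly different link function, requires $a>6$.

### 3.4 Proof of Theorem 1

Let $\mathcal F$ consist of the functions

$$\ell_\theta(\theta')-G^*,\qquad G'(\theta)h,\qquad G''(\theta)[h,h],$$

where $\theta,\theta'\in\Theta_D(R)$, $h\in E_D$ and $\|h\|_\sigma\le1$. Taking $\theta'=\theta$ shows that $\mathcal F$ contains $G(\theta)-G^*$. The next lemma is proved in Appendix A.

**Lemma 1.** *Under Assumption 1, w.h.p. we have $\|\xi\|_n\le C$, and every $f\in\mathcal F$ satisfies*

$$\|f\|_n\le2\|f\|+C\varepsilon,\qquad\|f\|\le2\|f\|_n+C\varepsilon,\qquad|\langle\xi,f\rangle_n|\le C\varepsilon(\|f\|_n+\varepsilon). \tag{10}$$

*On the same event, for all $f,g\in\mathcal F$,*

$$\|\xi-f\|_n^2\le\|\xi-g\|_n^2+\varepsilon^2\quad\Longrightarrow\quad\|f\|\le C(\|g\|+\varepsilon). \tag{11}$$

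We work on this event. Fix $\theta\in\Theta_D(R)$, and put

$$f=G(\theta)-G^*,\qquad g=\ell_\theta(\theta^\circ)-G^*,\qquad\Delta=\|G(\theta)-G(\theta^\circ)\|,\qquad e=\|\theta-\theta^\circ\|_s .$$

Since $G'(\theta)(\theta-\theta^\circ)=f-g$, the bounds (10) and Young's inequality give

$$\langle\nabla\mathcal L_n(\theta),\theta-\theta^\circ\rangle=\langle f-\xi,f-g\rangle_n\ge\tfrac14\|f\|_n^2-\|g\|_n^2-C\varepsilon^2 .$$

By (3), (4) and (10), we have $\|f\|_n\ge\Delta/2-C\varepsilon$ and $\|g\|_n\le2Be^2+C\varepsilon$. The right side is therefore at least

$$\tfrac1{32}\Delta^2-8B^2e^4-C\varepsilon^2 .$$

If $e\le\rho$, then (5) gives $Be^2\le\Delta/32$, and (6) follows.

Now take $\theta=\theta^\circ$ in (7). This yields $\langle\nabla\mathcal L_n(\tilde\theta),\tilde\theta-\theta^\circ\rangle\le\varepsilon^2+\delta^2R^2$. Combining with (6) and (3) proves the first bound in (8). The second follows from Assumption 2. ∎

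## 4 Optimization and Sampling Algorithms

### 4.1 Fast Global Convergence

Choose $J$ with $R_*J^{-(\alpha-s)}\le\rho/4$. Let $Z\subset\Theta_J(R_*)$ be a finite set that is $\rho/4$-dense in $\Theta_J(R_*)$ for the norm $\|\cdot\|_s$. Such a set is obtained by rounding coordinates toward zero on a lattice. Neither $J$ nor $Z$ depends on $n$. The convex cells

$$S_z=\{\theta\in\Theta_D(R_*):\|\theta-z\|_s\le\rho/2\},\qquad z\in Z,$$

cover $\Theta_D(R_*)$, because the coordinates beyond $J$ contribute at most $\rho/4$ to $\|\theta\|_s$.

In each cell, start from $\theta^0=z$ and choose $\theta^{t+1}\in S_z$ with

$$\|Y-\ell_{\theta^t}(\theta^{t+1})\|_n^2\le\min_{\theta\in S_z}\|Y-\ell_{\theta^t}(\theta)\|_n^2+\varepsilon^2. \tag{12}$$

This is a constrained Gauss–Newton step, of the kind studied by Kaltenbacher and Previatti de Souza (2018). Stop after $T=1+\lceil\log_{2\gamma}\log_2n\rceil$ steps. Let $\hat\theta$ be the final iterate, among the $|Z|$ runs, with the smallest value of $\mathcal L_n$.

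**Theorem 2.** *Suppose Assumptions 1 and 2 hold with $\gamma>1/2$. Then w.h.p. $\hat\theta$ satisfies the bounds (8). Computing it takes $O(\log\log n)$ queries and $\mathrm{poly}(n)$ arithmetic operations.*

**Remark.** The constant $|Z|$ may be exponential in a power of $B$. Section 5 shows that some dependence of this kind is unavoidable.

### 4.2 Posterior Sampling

Given $\hat\theta$ and a sufficiently large constant $C_1$, define the convex body

$$K=\Big\{\theta\in\Theta_D(R):\ \|\theta-\hat\theta\|_s\le C_1\varepsilon^\gamma,\ \ \|G'(\hat\theta)(\theta-\hat\theta)\|_n\le C_1\varepsilon\Big\}.$$

**Theorem 3.** *Suppose Assumptions 1 and 2 hold with $\gamma>1/2$. Then w.h.p., $\pi(K)\ge1-2e^{-D}$ and the restriction of $\pi$ to $K$ is log-concave. On this event, for any $\eta\in(0,1/2)$, one can draw a point whose law is within $\eta+2e^{-D}$ of $\pi$ in total variation, using $\mathrm{poly}(n,\log(1/\eta))$ queries and arithmetic operations.*

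Restricting to a region of log-concavity follows Nickl and Wang (2024). Here the region is shaped by the Jacobian, and the prior supplies the curvature that the likelihood lacks. This is why no smoothness beyond $\gamma>1/2$ is needed.

### 4.3 Proof of Theorem 2

Each update (12) is a convex quadratic program with two ellipsoidal constraints. Its feasible set is bounded and contains a $\|\cdot\|_\alpha$-ball of constant radius, centered at a suitable multiple of $z$. The ellipsoid method therefore solves it to the required accuracy in polynomial time. The number of queries is at most $|Z|(T+1)$.

Work on the event of Lemma 1, and consider a cell containing $\theta^\circ$. Put

$$\Delta_t=\|G(\theta^t)-G(\theta^\circ)\|,\qquad e_t=\|\theta^t-\theta^\circ\|_s\le\rho .$$

Apply (11) with $f=\ell_{\theta^t}(\theta^{t+1})-G^*$ and $g=\ell_{\theta^t}(\theta^\circ)-G^*$. By (3) and (4), this gives $\|f\|\le C(\varepsilon+e_t^2)$. A second use of (3) and (4), with $\|\theta^{t+1}-\theta^t\|_s\le e_t+e_{t+1}$, gives

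$$\Delta_{t+1}\le C_3(\varepsilon+e_t^2+e_{t+1}^2),$$

where $C_3\ge1$ does not depend on $\rho$. Take $\rho$ so small that $C_3\omega(\rho)\le1/2$. Then (5) absorbs the last term, leaving

$$\Delta_{t+1}\le2C_3(\varepsilon+e_t^2)\le C_4\max\{\varepsilon,\Delta_t^{2\gamma}\},\qquad C_4=4C_3B^2. \tag{13}$$

Let $\beta=C_4^{1/(2\gamma-1)}$ and $x_t=\beta\Delta_t$. Then (13) becomes

$$x_{t+1}\le\max\{\beta C_4\varepsilon,\ x_t^{2\gamma}\}.$$

Require also that $2C_3\beta\rho^2\le1/4$. For large $n$, the first inequality in (13) gives $x_1\le1/2$, and we have $\beta C_4\varepsilon\le1$. By induction,

$$x_{t+1}\le\max\{\beta C_4\varepsilon,\ 2^{-(2\gamma)^t}\}.$$

Our choice of $T$ now gives $\Delta_T\le C\varepsilon$.

Finally, $\mathcal L_n(\hat\theta)\le\mathcal L_n(\theta^T)$. Applying (11) with $f=G(\hat\theta)-G^*$ and $g=G(\theta^T)-G^*$ proves the first bound in (8). Assumption 2 gives the second. ∎

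### 4.4 Proof of Theorem 3

We first show that stability of $G$ passes to its derivative.

**Lemma 2.** *For $\theta\in\Theta(R)$ and $h\in\mathcal H^\alpha$, we have $\|h\|_s\le C\|G'(\theta)h\|^\gamma\|h\|_\alpha^{1-\gamma}$.*

*Proof.* By homogeneity, assume $\|h\|_\alpha=\rho$. Then $\theta+h\in\Theta(R+1)$ and $\|h\|_s\le\rho$. By (4) and (5),

$$\|G(\theta+h)-G(\theta)\|\le\|G'(\theta)h\|+\tfrac1{32}\|G(\theta+h)-G(\theta)\| .$$

Assumption 2 now gives $\|h\|_s\le B(2\|G'(\theta)h\|)^\gamma$. ∎

Work on the events of Lemma 1 and Proposition 1. Enlarge $C_2$ so that $\hat\theta\in A$.

**Step 1: $K$ contains the bulk of the posterior.** Let $\theta\in A$. Assumption 2 gives $\|\theta-\hat\theta\|_s\le C\varepsilon^\gamma$. Write

$$G'(\hat\theta)(\theta-\hat\theta)=\big(\ell_{\hat\theta}(\theta)-G^*\big)-\big(G(\hat\theta)-G^*\big). \tag{14}$$

Both terms lie in $\mathcal F$. By (4), both have $L^2(P)$-norm at most $C(\varepsilon+\varepsilon^{2\gamma})\le C\varepsilon$. By (10), their empirical norms are also at most $C\varepsilon$. Hence $A\subseteq K$ for a large constant $C_1$, and $\pi(K)\ge1-2e^{-D}$.

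Conversely, let $\theta\in K$. Then (14) and (10) give $\|\ell_{\hat\theta}(\theta)-G^*\|\le C\varepsilon$. Using (4) and (10) again, we obtain

$$\|G(\theta)-G^*\|_n\le C\varepsilon\qquad\text{for all }\theta\in K. \tag{15}$$

**Step 2: convexity on $K$.** Let $\theta\in K$ and $h\in E_D$, and put $q=G''(\theta)[h,h]$. Then

$$\nabla^2F_{\delta^2}(\theta)[h,h]=\|G'(\theta)h\|_n^2+\langle G(\theta)-G^*-\xi,\,q\rangle_n+\delta^2\|h\|_\alpha^2 .$$

Apply (10) with $h/\|h\|_\sigma$ in place of $h$, and use (15). This gives

$$\|G'(\theta)h\|_n^2\ge\tfrac18\|G'(\theta)h\|^2-C\varepsilon^2\|h\|_\sigma^2,$$

$$|\langle G(\theta)-G^*-\xi,q\rangle_n|\le C\varepsilon\big(\|q\|_n+\varepsilon\|h\|_\sigma^2\big)\le C\varepsilon\|h\|_s^2+C\varepsilon^2\|h\|_\sigma^2 .$$

Define $|\!|\!|h|\!|\!|^2=\|G'(\theta)h\|^2+\delta^2\|h\|_\alpha^2$. We have shown the second-order RSC bound

$$\nabla^2F_{\delta^2}(\theta)[h,h]\ge\tfrac18|\!|\!|h|\!|\!|^2-C\varepsilon\|h\|_s^2-C\varepsilon^2\|h\|_\sigma^2. \tag{16}$$

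Clearly $\|h\|_\alpha\le\delta^{-1}|\!|\!|h|\!|\!|$, so Lemma 2 gives $\|h\|_s\le C\delta^{\gamma-1}|\!|\!|h|\!|\!|$. With $\vartheta=(\alpha-\sigma)/(\alpha-s)>0$, interpolation gives $\|h\|_\sigma\le C\delta^{\gamma\vartheta-1}|\!|\!|h|\!|\!|$. The two negative terms in (16) therefore total at most

$$C\big(\delta^{2\gamma-1}\sqrt{\log n}+\delta^{2\gamma\vartheta}\log n\big)\,|\!|\!|h|\!|\!|^2 .$$

The prefactor tends to zero, since $\gamma>1/2$ and $\delta$ decays as a power of $n$. So $F_{\delta^2}$ is convex on $K$.

**Step 3: sampling.** We use the following consequence of Lovász and Vempala (2006, 2007). Let a convex body in $\mathbb R^D$ have diameter at most $r'$ and contain a given ball of radius $r$. Let $V$ be convex and $L$-Lipschitz on it. Given membership and evaluation oracles, the density proportional to $e^{-V}$ on the body can be sampled to total variation error $\eta$ at a cost polynomial in $D$, $r'/r$, $Lr'$ and $\log(1/\eta)$.

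Equip $E_D$ with the Euclidean norm $\|\cdot\|_\alpha$. The body $K$ has diameter at most $2R$. Since $\|\hat\theta\|_\alpha\le R-1$, it contains the ball of radius $\varepsilon/B$ about $\hat\theta$. The function $V=nF_{\delta^2}$ is $Cn$-Lipschitz on $K$, by Assumption 1 and the bound $\|\xi\|_n\le C$. Membership in $K$ needs only the Jacobian at $\hat\theta$, and each evaluation of $V$ is one query. Finally, $\pi(\cdot\mid K)$ is within $2e^{-D}$ of $\pi$ by Step 1. ∎

## 5 Sharpness of the Threshold

Applying Assumptions 1 and 2 to the pair $0$ and $j^{-\alpha}\mathbf e_j$, where $\mathbf e_j$ is the $j$th unit sequence, shows that they force $\gamma\le(\alpha-s)/(\alpha+\nu)$. The next theorem covers every such exponent that is at most $1/2$.

**Theorem 4.** *Let $\alpha>0$, $-\nu\le s<\alpha$, $\alpha+\nu>1/2$ and*

$$0<\gamma\le\min\Big\{\frac12,\ \frac{\alpha-s}{\alpha+\nu}\Big\}.$$

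*There are $\sigma\in[s,\alpha)$, a function $B(\cdot)$ and $c>0$ with the following property. For any $n$, any $N\ge2$ and any randomized estimator $\hat\theta$ making at most $N$ queries, there are a map $G$ satisfying Assumptions 1 and 2 and a point $\theta^*\in\Theta(1)$ such that*

$$\mathbb P\big(\|\hat\theta-\theta^*\|_s\ge c(\log N)^{-(\alpha-s)}\big)\ge\tfrac34 .$$

*This holds even if the estimator is given the function $G^*$ exactly, and each query returns $G(\theta)$ and all its derivatives.*

By Proposition 1 and Assumption 2, a posterior draw has error $O(\varepsilon^\gamma)$ w.h.p. for every $\gamma>0$. So when $\gamma\le1/2$, attaining (8) w.h.p. requires $N\ge\exp(n^{c})$ queries. The same is true of sampling the posterior w.h.p. to total variation error $1/4$.

*Proof.* We hide a bump in a linear map, as in the oracle lower bounds of Nemirovski and Yudin (1983). The bump is sheared so that the map stays injective while the data reveal nothing about its location.

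**Construction.** Let $P$ be uniform on $[0,1]$, and let $\varphi_j(x)=\sqrt2\cos(\pi jx)$ for $j\ge1$. Put

$$\kappa=\frac{\alpha-s}{\gamma}-\alpha\ge\nu,\qquad m=\Big\lceil\tfrac83\log(4N+4)\Big\rceil .$$

Choose $\sigma\in[s,\alpha)$ with $3(\alpha-\sigma)\le\alpha+\kappa-1/2$. In particular, $\sigma+\kappa>1/2$.

Define $v(\theta)\in\mathbb R^m$ by $v_i(\theta)=(m+i)^\alpha\theta_{m+i}$. For each fixed $t$, we have $|v(h)|\le Cm^{\alpha-t}\|h\|_t$. Let $G_0(\theta)=\sum_jb_j\theta_j\varphi_j$, where $b_j=m^{-\alpha-\kappa}j^\alpha$ for $m<j\le2m$ and $b_j=j^{-\kappa}$ otherwise. Then $j^{-\kappa}\le b_j\le Cj^{-\kappa}$.

Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi(0)=1$ that vanishes on $[1/4,\infty)$. For $w\in\{\pm m^{-1/2}\}^m$, set

$$G_w(\theta)=G_0(\theta)+m^{-\alpha-\kappa}\,\chi\big(|v(\theta)-w|^2\big)\,\psi_w,\qquad\psi_w=1-\sum_{i=1}^mw_i\varphi_{m+i}.$$

Let $\theta^w$ be supported on $m<j\le2m$, with $v(\theta^w)=w$. Then $\|\theta^w\|_\alpha=1$, and $G_w(\theta^w)$ is the constant function $m^{-\alpha-\kappa}$, whatever the value of $w$.

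**Assumption 1.** The linear map $G_0$ satisfies all three conditions, because $\sigma+\kappa>1/2$ and $\kappa\ge\nu$. The derivatives of $v\mapsto\chi(|v-w|^2)$ of order at most three have operator norms bounded independently of $m$. Also $\|\psi_w\|=\sqrt2$ and $\|\psi_w\|_\infty\le C\sqrt m$. The bump term thus satisfies the three conditions with the following constants:

- $Cm^{1/2-\alpha-\kappa+j(\alpha-\sigma)}$ in condition 1, for $j\le3$;
- $Cm^{\nu-\kappa}$ in condition 2;
- $Cm^{\alpha-\kappa-2s}=Cm^{(\alpha-s)(2-1/\gamma)}$ in condition 3.

All three are bounded uniformly in $m$. The last is bounded because $\gamma\le1/2$.

**Assumption 2.** Let $t,t'$ be the values of the factor $\chi$ at $\theta,\theta'$. The constant function is orthogonal to every $\varphi_j$, so

$$m^{-\alpha-\kappa}|t-t'|\le\|G_w(\theta)-G_w(\theta')\| .$$

It follows that

$$\|\theta-\theta'\|_{-\kappa}\le\|G_0(\theta-\theta')\|\le(1+\sqrt2)\,\|G_w(\theta)-G_w(\theta')\| .$$

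Interpolating with the bound on $\|\theta-\theta'\|_\alpha$ gives Assumption 2 with exponent $(\alpha-s)/(\alpha+\kappa)=\gamma$.

**Indistinguishability.** Draw $w$ uniformly at random. For a fixed $v$, the inequality $|v-w|\le1/2$ implies $v\ne0$ and $\langle v/|v|,w\rangle\ge\sqrt3/2$. By Hoeffding's inequality, this has probability at most $e^{-3m/8}$.

Run the estimator with the oracle $G_0$ and data generated from the regression function $m^{-\alpha-\kappa}$. Its queries and its output are independent of $w$. With probability at least $1-(N+1)e^{-3m/8}\ge3/4$, all of them satisfy $|v(\theta)-w|>1/2$. The maps $G_w$ and $G_0$ agree on this open set, so the run then coincides with the run on the problem $(G_w,\theta^w)$. Its output satisfies

$$\|\hat\theta-\theta^w\|_s\ge cm^{s-\alpha}|v(\hat\theta)-w|\ge c'(\log N)^{-(\alpha-s)}.$$

Averaging over $w$ shows that some fixed $w$ has the stated property. ∎

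When $\gamma>1/2$, the same maps satisfy the assumptions with $B$ of order $m^{(\alpha-s)(2-1/\gamma)}$. A number of queries exponential in a power of $B$ is therefore necessary, as remarked after Theorem 2.

## 6 Discussion

For smooth forward maps, a stability exponent above $1/2$ makes both estimation and posterior sampling possible in polynomial time, and no smaller exponent does so in general. The positive results rest on restricted strong convexity under a side constraint, which yields a basin of constant radius.

The results have several limits. The upper bounds are stated in a real-arithmetic query model, and their constants can be very large. The estimation rate loses a logarithmic factor. We do not claim that a local Markov chain mixes from an arbitrary start. The lower bound is a worst-case statement and does not exclude fast algorithms that exploit a particular equation. It would be useful to know whether the initial search can be avoided for the X-ray transform, and what can be said about problems with only logarithmic stability, such as the Calderón problem.

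## Appendix A. Auxiliary Results

### A.1 Proof of Lemma 1

The bound $\|\xi\|_n\le C$ is a chi-square tail bound. By condition 1 of Assumption 1, the members of $\mathcal F$ are uniformly bounded. They are also $C$-Lipschitz, from $\|\cdot\|_\sigma$ to $\|\cdot\|_\infty$, in parameters that range over bounded subsets of $E_D\times E_D$. So $\mathcal F$ has a $1/n$-net in the supremum norm with at most $(Cn)^{2D}$ elements.

Put $y=3D\log(Cn)$, so that $y/n\le C\varepsilon^2$. Fix $f$ in the net. Bernstein's inequality gives, with probability at least $1-2e^{-y}$,

$$\big|\|f\|_n^2-\|f\|^2\big|\le C\varepsilon\|f\|+C\varepsilon^2\le\tfrac12\|f\|^2+C\varepsilon^2 .$$

Given the design, $\langle\xi,f\rangle_n$ is centered Gaussian with variance $\|f\|_n^2/n$. Hence $|\langle\xi,f\rangle_n|\le C\varepsilon\|f\|_n$ with probability at least $1-2e^{-y}$. A union bound proves (10) on the net. It extends to $\mathcal F$ because $1/n\le\varepsilon^2$ and $\|\xi\|_n\le C$.

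For (11), expand the squares and use (10) to get

$$\|f\|_n^2\le\|g\|_n^2+C\varepsilon(\|f\|_n+\|g\|_n+\varepsilon).$$

Thus $\|f\|_n\le C(\|g\|_n+\varepsilon)$, and (10) converts this to population norms. ∎

### A.2 Proof of Proposition 1

The argument follows the prior-mass method of Ghosal, Ghosh and van der Vaart (2000). Put $f_\theta=G(\theta)-G^*$. The likelihood ratio

$$\Lambda(\theta)=\exp\big(n\langle\xi,f_\theta\rangle_n-\tfrac n2\|f_\theta\|_n^2\big)$$

has expectation one, and $d\pi\propto\Lambda\,d\Pi$.

**The normalizing constant.** Let

$$Q=\big\{h\in E_D:\ |h_j|\le j^{-\alpha}D^{-1/2}(j/D)^{\alpha+\nu}\text{ for all }j\le D\big\}.$$

Every $h\in Q$ has $\|h\|_\alpha\le1$ and $\|h\|_{-\nu}\le\delta$. Moreover,

$$\Pi(Q)\ge\prod_{j\le D}c\,(j/D)^{\alpha+\nu}\ge e^{-CD},$$

since $D!\ge(D/e)^D$. As $Q$ is symmetric, $\Pi(\theta^\circ+Q)\ge e^{-DR_*^2/2}\,\Pi(Q)$.

On $\theta^\circ+Q$ we have $\|f_\theta\|\le C\delta$ and $\|f_\theta\|_\infty\le C$, with constants that involve $B(\cdot)$ only through $B(R_*+1)$. Let $\bar f$ and $\bar q$ be the averages of $f_\theta$ and $|f_\theta|^2$ under $\Pi$ conditioned on this set. Jensen's inequality gives

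$$\log\int\Lambda\,d\Pi\ge-CD+\sum_{i=1}^n\Big(\langle\xi_i,\bar f(X_i)\rangle-\tfrac12\bar q(X_i)\Big).$$

By Bernstein's inequality, $\sum_i\bar q(X_i)\le CD$ w.h.p. Since $|\bar f|^2\le\bar q$, the Gaussian sum is then at least $-CD$ w.h.p. Hence w.h.p.

$$\int\Lambda\,d\Pi\ge e^{-C_0D}, \tag{17}$$

where $C_0$ does not depend on $R$.

**The choice of $R$.** Under $\Pi$, the variable $D\|\theta\|_\alpha^2$ is chi-square with $D$ degrees of freedom. So $\Pi(\|\theta\|_\alpha>R)\le2^{D/2}e^{-R^2D/4}$. By Fubini's theorem and Markov's inequality, the integral of $\Lambda$ over this set exceeds $e^D$ times this bound with probability at most $e^{-D}$. Fix $R\ge R_*+1$ with $R^2\ge4(C_0+3)$. Then (17) gives $\pi(\|\theta\|_\alpha>R)\le e^{-D}$.

**Prediction error.** For $\theta\in\Theta_D(R)$, Lemma 1 gives

$$\log\Lambda(\theta)\le n\big(C\varepsilon^2-\|f_\theta\|^2/32\big).$$

This is at most $-(C_0+1)D$ when $\|f_\theta\|>C_2\varepsilon$ and $C_2$ is large. By (17), such points have posterior mass at most $e^{-D}$. ∎

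## Appendix B. Proofs of the Corollaries

Below, constants are uniform over bounded subsets of $\mathcal H^\alpha$, and we identify sequences with functions. We take any $\sigma\in(1/2,\alpha)$, so that (9) and the Sobolev embedding give $\|h\|_{L^\infty}\le C\|h\|_\sigma$.

### B.1 Proof of Corollary 1

The propagator depends analytically on $\Phi\in C(M)$. By Duhamel's formula, its $j$th derivative is a sum of time-ordered integrals of the directions $h_i$, separated by propagators. These propagators are orthogonal matrices, so

$$|G^{(j)}(\theta)[h_1,\dots,h_j](x)|\le C\prod_{i\le j}\int_x|h_i|\,dt .$$

This proves condition 1 of Assumption 1.

The boundary of $M$ is strictly convex. The length of a geodesic is therefore at most a constant times the cosine of its angle with the inner normal (Sharafutdinov, 1994, Chapter 4). Hölder's inequality and Santaló's formula then give

$$\int\Big(\int_x|h|\,dt\Big)^p\,dP(x)\le C\|h\|_{L^p(M)}^p,\qquad p=2,4 .$$

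The case $p=2$ is condition 2 with $\nu=0$. The case $p=4$, together with $H^{1/2}(M)\subset L^4(M)$ and (9), is condition 3 with $s=1/4$.

For stability we use two estimates of Monard, Nickl and Paternain (2021, Section 2). On a simple surface, uniformly over skew-symmetric fields $\Phi,\Psi$ in a bounded subset of $C^2(M)$, the difference $f=G(\Phi)-G(\Psi)$ satisfies

$$\|\Phi-\Psi\|_{L^2}\le C\|f\|_{H^1(\partial_+SM)},\qquad\|f\|_{H^2(\partial_+SM)}\le C\|\Phi-\Psi\|_{H^2}.$$

They apply because $H^a(M)\subset C^2(M)$ for $a>3$. With $h=\Phi-\Psi$, interpolation and (9) give

$$\|h\|_0\le C\|f\|^{1/2}\|h\|_{H^2}^{1/2}\le C\|f\|^{1/2}\|h\|_0^{(1-2/a)/2}.$$

Hence $\|h\|_0\le C\|f\|^{a/(a+2)}$. Finally, $\|h\|_{1/4}\le C\|h\|_0^{1-1/(2a)}$, which yields the stated $\gamma$. ∎

### B.2 Proof of Corollary 2

Let $W$ be the inverse of $e^\Phi-\frac12\Delta$ with zero boundary values. By the maximum principle, its kernel is dominated by the Green kernel of $-\frac12\Delta$. So $W$ is bounded on $L^\infty$ and, since $d\le3$, from $L^1$ to $L^2$. The Feynman–Kac formula gives $c\le u\le C$. The solution depends analytically on $\Phi\in L^\infty$, and differentiating the equation in a direction $h$ gives

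$$u'=-W[e^\Phi hu],\qquad u''=-W[e^\Phi(h^2u+2hu')],$$

with a similar formula at third order. The $L^\infty$-bound on $W$ gives condition 1 of Assumption 1. The bound from $L^1$ to $L^2$ gives $\|u'\|\le C\|h\|_0$ and $\|u''\|\le C\|h\|_0^2$, which are conditions 2 and 3.

Since $a>d/2$, the function $e^\Phi$ is bounded in $H^a$ and multiplies $H^t$ boundedly for $0\le t\le a$. Elliptic regularity, applied repeatedly to $\Delta u=2e^\Phi u$, gives $\|u\|_{H^{a+2}}\le C$. As in Nickl, van de Geer and Wang (2020), the identity $e^\Phi=\Delta u/(2u)$ and interpolation now give

$$\|\Phi_1-\Phi_2\|_{L^2}\le C\|u_1-u_2\|_{H^2}\le C\|u_1-u_2\|^{a/(a+2)}.$$

This is Assumption 2 with $s=0$. ∎
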